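# Approximation schemes for minimum-cost $k$-connected spanning subgraphs in minor-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give polynomial-time approximation schemes for finding a minimum-cost $k$-edge-connected or $k$-vertex-connected spanning subgraph of a graph that excludes a fixed minor, for every fixed $k$. The costs are arbitrary, and every edge may be bought at most once. To the best of our knowledge, earlier schemes for these problems were confined to planar graphs and, except for $2$-edge-connectivity, required a restriction on the costs. Unless $\mathsf P=\mathsf{NP}$, the result does not extend to graphs that exclude a topological minor.

The algorithm is a local search whose neighborhoods have exponential size and are explored by dynamic programming. For the analysis, we decompose the union of the current solution and a better one into unbreakable parts. Inside such a part, exchanging one solution for the other on a region harms connectivity only near the boundary of the region. The excluded minor provides a region where this harm is cheap to repair.

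## 1 Introduction

### 1.1 Connectivity problems in minor-free graphs

A basic task in network design is to select a cheap network that survives the failure of a few links or nodes. In the *$k$-edge-connected spanning subgraph* problem ($k$-ECSS), we are given a graph with nonnegative edge costs and ask for a cheapest spanning subgraph that is $k$-edge-connected. The problem $k$-VCSS asks for $k$-vertex-connectivity instead. Both problems are APX-hard already for $k=2$, even on graphs of bounded degree [Fer98, CKK02]. On planar graphs they are NP-hard, as they generalize Hamiltonicity. The natural goal on planar and minor-free graphs is therefore a polynomial-time approximation scheme (PTAS).

Czumaj, Grigni, Sissokho, and Zhao [CGSZ04] gave such schemes for planar graphs with unit costs and $k=2$. For arbitrary costs and $k=2$, Berger, Czumaj, Grigni, and Zhao [BCGZ05] obtained quasi-polynomial schemes, and Berger and Grigni [BG07] found a PTAS for planar $2$-ECSS. Zheng [Zhe17] treated $k=3$ with unit costs. Recently, Neuwohner, Traub, and Zenklusen [NTZ25] obtained schemes for planar $k$-ECSS, $k$-VCSS, and edge-connectivity augmentation for every fixed $k$, provided the ratio between the largest and the smallest cost is bounded.

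Two obstacles, both discussed in [NTZ25], stand in the way of the usual framework of Baker [Bak94] and Klein [Kle08]. First, that framework starts from a subgraph of cost $O(\mathrm{OPT})$ that contains a near-optimal solution, and it is unclear how to find one for arbitrary costs. Second, it buys and contracts a cheap set of edges. This works, also in minor-free graphs [DHK11], if one may buy $k$ copies of an edge. A single copy, however, does not make its ends $k$-connected. The results above overcome the second obstacle by using a planar embedding.

Our main result needs neither an embedding nor an assumption on the costs.

**Theorem 1.1.** *Fix positive integers $h,k$ and $\varepsilon>0$. There is a deterministic polynomial-time algorithm that, given a $k$-edge-connected $K_h$-minor-free graph with nonnegative rational edge costs, finds a $k$-edge-connected spanning subgraph of cost at most $1+\varepsilon$ times the minimum. The same holds for $k$-vertex-connectivity.*

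Note that planar graphs are at most $5$-vertex-connected, whereas minor-free classes contain large $k$-vertex-connected graphs for every $k$, for instance $K_{k,n}$. Giving existing edges cost zero yields the following.

**Corollary 1.2.** *For fixed $h$ and $k$, there is a PTAS for making a graph $k$-edge-connected, or $k$-vertex-connected, by adding a cheapest subset of given candidate edges, provided the graph together with all candidates is $K_h$-minor-free.*

### 1.2 Local search and unbreakability

Our algorithm never sparsifies the input. It repeatedly replaces the current solution by a cheaper one that differs from it in a tree-like way. Local search with large moves found by dynamic programming was used for tree augmentation by Traub and Zenklusen [TZ22]. Analyzing local search by dividing the union of two solutions into regions goes back to [CH12, MR10]; see [CKM19] for minor-free graphs.

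The analysis relies on tree decompositions into unbreakable parts, due to Cygan et al. [CLP+19, CKL+21]. Pilipczuk et al. [PSS+22] exploited, for model checking, that a few failures have only a local effect on an unbreakable bag and that contracting the components below a bag preserves sparsity. We need versions of both facts. Our main combinatorial statement, Lemma 5.4, bounds the effect of an exchange linearly in the size of its boundary. The splitting step in its proof resembles one used for connectivity sparsifiers [CDK+21]. We also use a depth-first search order taken from the connectivity oracle of Kosinas [Kos23].

**Organization.** Section 2 outlines the proof and Section 3 collects the tools. Section 4 defines the neighborhood of a solution and shows how to search it. Sections 5 and 6 analyze a single exchange. Section 7, the only place where the excluded minor matters, finds a good region to exchange. Theorem 1.1 is proved in Section 8.

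## 2 Overview

**Exchanges.** Let $H$ be the current solution. We compare it with a solution $O$ that minimizes $c(O)+\gamma\,c(O\triangle H)$ for a small $\gamma>0$. Suppose we find $R\subseteq H\triangle O$ such that both $H\triangle R$ and $O\triangle R$ can be made feasible at a cost much smaller than $\gamma\,c(R)$. The choice of $O$ then forces $O$ to be noticeably cheaper than $H$ on $R$. Hence the exchange improves $H$, even after the repair.

**Exposed edges.** Embed $R$ in a region $J$ of $L=H\cup O$. A cut with many edges in $J$ is covered by buying every edge of $J$ to a small fractional extent. A small cut of $J$ that also disconnects $L$ is covered by both solutions. What remains are small cuts of $J$ that separate its boundary vertices. We call their edges *exposed* and buy them.

**Unbreakability.** In a long and thin region, all edges may be exposed. Such a region has to be exchanged as a whole. We therefore decompose $L$ into unbreakable parts, and regard each subtree below a node as a single *item*. We prove that at any node, only $O(b)$ items contain edges exposed in a region with $b$ boundary vertices.

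**Choosing the region.** If the cost at some node is spread over many items, then separators give a region with boundedly many items and a comparatively small boundary. If the cost is concentrated on a few items, then we keep those and descend. Either way, $R$ meets boundedly many items at every node, and so does a minimal repair. Such a modification can be found by dynamic programming without knowing $O$. For this, we arrange that every subtree of the decomposition occupies few intervals in an order computed from $H$.

## 3 Preliminaries

### 3.1 Graphs

We fix $h\ge4$, $k\ge1$, and $0<\varepsilon<1$, and treat the *edge variant* and the *vertex variant* together. The input $G=(V,E)$ has $n\ge2$ vertices. In the vertex variant, $G$ is simple and $n>k$. In the edge variant we allow parallel edges, and keep only the $k$ cheapest between any two vertices. This does not change the optimum.

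**Basic notation.** We identify a set of edges with the spanning subgraph it forms. A vertex set *spans* an edge if it contains both ends, and the edge *touches* the set if the set contains at least one end. For edge sets $J\subseteq Q$, the *boundary* $\partial_QJ$ consists of the vertices incident both with $J$ and with $Q\setminus J$.

A *fault set* $\Phi$ is a set of vertices and edges, and $Q-\Phi$ is obtained by deleting them. We regard components as vertex sets. A component of $Q-\Phi$ *contains* an edge if that edge survives and the component spans it.

**Feasibility.** A *cut* is a partition $(A,S,B)$ of $V$ with $A,B\neq\emptyset$ and $|S|<k$. In the edge variant we also require $S=\emptyset$. Let $\delta_Q(A,B)$ be the set of edges of $Q$ between $A$ and $B$. By Menger's theorem, $Q\subseteq E$ is a feasible solution if and only if
$$|\delta_Q(A,B)|+|S|\ge k\qquad\text{for every cut }(A,S,B).$$

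**Tree decompositions.** All tree decompositions are rooted. For a node $x$, let $\mathsf{adh}(x)$ be the intersection of $\mathsf{bag}(x)$ with the bag of its parent; this is empty at the root. Let $\mathsf{cone}(x)$ be the union of the bags in the subtree of $x$, and let $\mathsf{comp}(x)=\mathsf{cone}(x)\setminus\mathsf{adh}(x)$. All neighbors of $\mathsf{comp}(x)$ outside this set lie in $\mathsf{adh}(x)$. The sets $\mathsf{comp}(y)$ of distinct children $y$ of a node are disjoint and nonadjacent.

**Unbreakability.** A *separation* is a pair $(A,B)$ of sets covering all vertices, with no edge between $A\setminus B$ and $B\setminus A$. Its *order* is $|A\cap B|$. A vertex set is *$K$-unbreakable* if for every separation $(A,B)$ of order at most $K$, one of $A,B$ contains at most $K$ of its vertices.

**Theorem 3.1** ([CKL+21]). *For every $K$, every graph has a tree decomposition in which all sets $\mathsf{adh}(x)$ have size at most $K$ and all bags are $K$-unbreakable.*

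### 3.2 Further tools

**Theorem 3.2** ([FT89, Fra09]). *Consider a digraph on $V$ and a vertex $z$. Take the polytope of assignments of values in $[0,1]$ to the arcs such that, for every cut $(A,S,B)$ with $z\in A$, the arcs from $A$ to $B$ have total value at least $k-|S|$. In both variants, this polytope is integral.*

We use it through the following standard consequence.

**Lemma 3.3.** *Let $\xi\in[0,1]^E$ satisfy $\xi(\delta_E(A,B))+|S|\ge k$ for every cut, and let $c'$ be nonnegative costs. Then the support of $\xi$ contains a feasible set of $c'$-cost at most $2k\sum_ec'(e)\xi(e)$.*

*Proof.* Replace each edge $e$ of the support by two opposite arcs of value $\xi(e)$. For a vertex $z$, Theorem 3.2 gives an integral point of cost at most $2\sum_ec'(e)\xi(e)$. Its underlying edges satisfy all cuts with $z\notin S$. Take the union over $k$ distinct vertices $z$. In the edge variant, one vertex suffices. ∎

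The next statement is the bound on the number of important separators.

**Theorem 3.4** ([Mar06, CLL09]). *Let $\tau,z$ be nonadjacent vertices of a graph, and consider vertex sets of size at most $\ell$ that avoid $\tau,z$ and separate them. There is a family of at most $4^\ell$ such sets with the following property. For every such set $S$, the family has a member $S'$ such that every vertex reachable from $\tau$ after deleting $S$ is also reachable from $\tau$ after deleting $S'$.*

Put $\rho(a,b)=(a+b)4^{a+b}$.

**Lemma 3.5.** *Let $\tau$ be a vertex and $Y$ a vertex set of a graph $\Gamma$. Suppose that for every $y\in Y$ there is a fault set $\Phi_y$ of size at most $a$, and a component $C_y$ of $\Gamma-\Phi_y$, such that $\tau,y\in C_y$ and $|C_y\cap Y|\le b$. Then $|Y|\le\rho(a,b)$.*

*Proof.* Subdivide all edges, so that all faults become vertices. Add a vertex $z$, and for each $y\in Y$ a vertex $y'$ adjacent to $y$ and $z$. The set $\Phi_y\cup\{v':v\in C_y\cap Y\}$ separates $\tau$ from $z$ and leaves $y$ reachable from $\tau$. So does a member of the family given by Theorem 3.4 for $\ell=a+b$, and that member must contain $y'$. ∎

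**Theorem 3.6** ([DH08]). *A $K_h$-minor-free graph with no $\ell\times\ell$ grid minor has treewidth $O_h(\ell)$.*

We also use Ramsey's theorem for pairs and the sunflower lemma.

### 3.3 Costs and constants

We may assume that the costs are positive integers bounded by a polynomial in $n$. Indeed, guess the largest cost $c^*$ in an optimal solution and delete all more expensive edges. The case $c^*=0$ is trivial. Otherwise, replace $c(e)$ by $1+\lfloor c(e)|E|/(\varepsilon c^*)\rfloor$. This loses a factor of at most $1+\varepsilon$, which is absorbed by rescaling $\varepsilon$.

Let $\iota(\ell)=2^\ell(\ell+1)^3$. The following constants depend only on $k$ and $\varepsilon$:
$$\gamma=\varepsilon/3,\qquad \eta=\gamma/(50k),\qquad w=\lceil k/\eta\rceil,\qquad p=w+k,$$
$$s_0=4p+2p\cdot4^p,\qquad s=s_0\,\iota(2p),\qquad K=4p+2s,\qquad q=kK^2+3K.$$
A fault set is *admissible* if it consists of at most $w$ edges and fewer than $k$ vertices, with no vertices in the edge variant. In particular, its size is less than $p$.

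## 4 The neighborhood of a solution

### 4.1 Ordering the vertices

**Lemma 4.1.** *Given a connected graph $H$, one can compute in polynomial time a linear order of its vertices such that, for every $\ell$ and every fault set $\Phi$ of size at most $\ell$, every component of $H-\Phi$ is a union of at most $\iota(\ell)$ intervals.*

*Proof.* By subdividing all edges and later restricting the order to the original vertices, we may assume that $\Phi$ consists of vertices.

Take a depth-first search tree $T$, and write $T_v$ for the subtree of $v$. For a nonroot vertex $v$, let $\mathsf{up}(v)$ be the increasing list of depths of those proper ancestors of $v$ that have a neighbor in $T_v$. Sort the children of every vertex lexicographically by these lists, and take the resulting preorder. Every $T_v$ is an interval.

Call $T_v$ *loose* if it avoids $\Phi$ and the parent of $v$ belongs to $\Phi$. Any other component of $T-\Phi$ contains the root or the parent of a vertex of $\Phi$. There are at most $\ell+1$ of those, and each consists of at most $\ell+1$ intervals.

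Fix $z\in\Phi$. The ancestors of $z$ outside $\Phi$ form at most $\ell$ paths, which we call segments. The *signature* of a child $v$ of $z$ records the longest prefix of $\mathsf{up}(v)$ that refers only to vertices of $\Phi$, together with the segment of the next entry, if there is one. There are at most $2^\ell(\ell+1)$ signatures, and children with equal signatures are consecutive. Fewer than $\ell$ children of $z$ have a subtree that is not loose. Hence the loose subtrees with a given signature occupy at most $\ell$ intervals.

If the signature names a segment, then all these subtrees lie in the component of $H-\Phi$ containing that segment. Otherwise each of them is a component by itself. So every component is either a single loose subtree, or a union of some of the at most $(\ell+1)^2+\ell^2\,2^\ell(\ell+1)\le\iota(\ell)$ intervals listed above. ∎

Until the end of Section 7 we fix a feasible set $H$ and its order from Lemma 4.1. Let $P$ be the path visiting $V$ in this order. Its edges are auxiliary and cannot be bought.

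### 4.2 Items and neighbors

Let $H\subseteq Q\subseteq E$. A *decomposition of $Q$* is a tree decomposition of $Q\cup P$ as in Theorem 3.1, for our constant $K$. For a node $x$, let $Q_x$ be the set of edges of $Q$ that touch $\mathsf{comp}(x)$. Then $\partial_QQ_x\subseteq\mathsf{adh}(x)$.

We partition $Q_x$ into the *items at $x$*. These are the nonempty sets $Q_y$ for children $y$ of $x$, and the singletons of all remaining edges. The remaining edges are spanned by $\mathsf{bag}(x)$. Every item has at most $K$ boundary vertices.

**Definition 4.2.** A subset of $Q$ is *$t$-narrow* in a decomposition of $Q$ if it meets at most $t$ items at every node. A feasible set $H'$ is a *$t$-neighbor* of $H$ if $H\triangle H'$ is $t$-narrow in some decomposition of $H\cup H'$.

**Lemma 4.3.** *For fixed $t$, one can compute in polynomial time a feasible set that is at most as expensive as every $t$-neighbor of $H$.*

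*Proof.* A *frame* is a pair $(X,N)$ of disjoint vertex sets, where $X$ is a union of at most $K+1$ intervals and $|N|\le K$. There are $n^{O(K)}$ frames. A *filling* of the frame is a set $F\subseteq E$ of edges that touch $X$ and are spanned by $X\cup N$.

Consider labelings of $X\cup N$ by $\mathsf A,\mathsf S,\mathsf B$, where $\mathsf S$ is not used in the edge variant. The *value* of a labeling is the number of $\mathsf S$-vertices in $X$ plus the number of edges of $F$ joining $\mathsf A$ to $\mathsf B$. The *type* of $F$ has one entry for each labeling of $N$ and each subset of $\{\mathsf A,\mathsf B\}$. This entry is the minimum value of an extension that uses all labels of that subset on $X$, truncated at $k$. It equals $k$ if there is no such extension.

Each frame has boundedly many types. The type can be computed in polynomial time: guess the fewer than $k$ contributing vertices and edges, and note that each component of the rest must get a single label. The type of a filling of $(V,\emptyset)$ determines whether it is feasible.

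Say that a filling $F$ of $(X,N)$ is *assembled* from fillings $F_1,\dots,F_m$ of frames $(X_i,N_i)$, where $0\le m\le t$, if the following hold for $X'=\bigcup_iX_i$:

- the sets $X_i$ are pairwise disjoint proper subsets of $X$, and $N_i\subseteq(X\cup N)\setminus X'$;
- $F=F_0\cup F_1\cup\dots\cup F_m$, where no edge of $F_0$ touches $X'$;
- $F_0$ differs in at most $t$ edges from the set of edges of $H$ that touch $X$ but not $X'$.

Once the labels outside $X'$ are fixed, the sets $X_i$ contribute independently to the value. Hence replacing $F_i$ by a filling of the same type does not change the type of $F$.

Process the frames by increasing $|X|$. For every type, store a cheapest filling among those assembled from previously stored ones. There are polynomially many candidates. Return the cheapest stored feasible filling of $(V,\emptyset)$.

For correctness, let $H'$ be a $t$-neighbor, let $Q=H\cup H'$, and fix a witnessing decomposition. For a node $x$, let $N_x\subseteq\mathsf{adh}(x)$ be the neighborhood of $\mathsf{comp}(x)$ in $Q$. Since the decomposition covers $P$, every maximal interval of $\mathsf{comp}(x)$ except possibly the last is followed by a vertex of $\mathsf{adh}(x)$. So $(\mathsf{comp}(x),N_x)$ is a frame, and $H'\cap Q_x$ is a filling of it.

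If $\mathsf{comp}(x)=\mathsf{comp}(y)$ for a child $y$, then the frames and fillings of $x$ and $y$ coincide. Otherwise $H'\cap Q_x$ is assembled from the sets $H'\cap Q_y$, taken over the children $y$ for which $Q_y$ meets $H\triangle H'$. By induction, we store a filling of the same type as $H'\cap Q_x$ and of no larger cost. Applying this at the root proves the lemma. ∎

## 5 Exposed edges

In this section we fix $H\subseteq Q\subseteq E$ and a decomposition of $Q$. A *transversal* is a set of edges taken from distinct items at one node.

### 5.1 Transversals are hard to split

**Lemma 5.1.** *Let $Y$ be a transversal.*

1. *If $(A,B)$ is a separation of $Q\cup P$ of order at most $K$, then $A$ or $B$ spans at most $q$ edges of $Y$.*
2. *Let $|\Phi|\le2p$, and let $X$ be a union of components of $Q-\Phi$ that is also a union of at most $s$ intervals. Then $X$ or $V\setminus X$ spans at most $q$ edges of $Y$.*

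*Proof.* Let $Y$ be a transversal at $x$. For the first point, assume by symmetry that $|A\cap\mathsf{bag}(x)|\le K$. Then $A$ spans at most $kK^2$ singleton items.

Suppose $A$ spans an edge of an item $Q_y$, so that $A$ meets $\mathsf{comp}(y)$. We may assume $\mathsf{comp}(y)\ne V$, as otherwise there is only one item. At most $K$ of the sets $\mathsf{comp}(y)$ meet $A\cap B$. For any other such $y$, walk along $P$ from a vertex of $A\cap\mathsf{comp}(y)$ until leaving $\mathsf{comp}(y)$. The walk stays in $A\setminus B$ until its last vertex, which therefore lies in $A\cap\mathsf{bag}(x)$. Since $P$ has maximum degree two, this happens for at most $2K$ children. The total is at most $q$.

For the second point, let $\Sigma$ consist of the vertices of $\Phi$, the ends of the edges of $\Phi$, and the first and last vertices of the intervals. Then $(X\cup\Sigma,(V\setminus X)\cup\Sigma)$ is a separation of $Q\cup P$ of order at most $4p+2s=K$, and the first point applies. ∎

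A *ring* of length $m$ consists of distinct edges $e_1,\dots,e_m$ forming a transversal, and admissible fault sets $\Phi_1,\dots,\Phi_m$, such that:

- all intersections $\Phi_i\cap\Phi_j$ with $i\ne j$ are equal to the same set $\Phi_0$;
- for $l\ne i$, the set $\Phi_i$ contains neither $e_l$ nor an end of $e_l$;
- for $i<j$, no component of $Q-\Phi_i-\Phi_j$ contains both an *inner* edge $e_l$, with $i<l<j$, and an *outer* edge $e_l$, with $l<i$ or $l>j$.

**Lemma 5.2.** *The length of a ring is bounded in terms of $k$ and $\varepsilon$.*

*Proof.* Suppose $m$ is large. Consider indices $i<j$ that are multiples of $q+2$, so that there are more than $q$ inner and more than $q$ outer edges. Let $X$ be the union of the components of $Q-\Phi_i-\Phi_j$ that contain inner edges. By Lemma 5.1, $X$ is not a union of $s$ intervals. As $H\subseteq Q$, Lemma 4.1 implies that $X$ consists of more than $s_0$ components of $H-\Phi_i-\Phi_j$.

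At most $4p$ of these components contain an end of an edge of $\Phi_i\cup\Phi_j$. The others have their neighborhood in $H$ inside $\Phi_i\cup\Phi_j$, so more than $2p$ of them have the same neighborhood $N$. Feasibility of $H$ gives $|N|\ge k$. In the edge variant this is already a contradiction.

In the vertex variant, each of $\Phi_i,\Phi_j$ has fewer than $k$ vertices. Hence $N$ contains vertices $a_{ij}\in\Phi_i\setminus\Phi_0$ and $b_{ij}\in\Phi_j\setminus\Phi_0$. They are joined by $2p+1$ internally disjoint paths in $H$. Moreover, both have a neighbor in one component $C_{ij}$ of $Q-\Phi_i-\Phi_j$ that contains an inner edge.

Number the elements of each $\Phi_i$, and color the pair $i<j$ by the numbers of $a_{ij}$ and $b_{ij}$. Let $\mu=4p\,\rho(2p,1)+3$. Ramsey's theorem gives indices $i_1<\dots<i_{2\mu}$ such that for $\alpha<\beta$, the vertex $a_{i_\alpha i_\beta}=:a_\alpha$ depends only on $\alpha$, and $b_{i_\alpha i_\beta}=:b_\beta$ only on $\beta$.

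Write $C_\alpha=C_{i_\alpha i_{\alpha+1}}$, and let $d_\alpha\in C_\alpha$ be an end of an inner edge of the pair $(i_\alpha,i_{\alpha+1})$. By the definition of a ring, $C_\alpha$ contains no $d_\beta$ with $\beta\ne\alpha$. By Lemma 3.5, every vertex lies in at most $\rho(2p,1)$ of the sets $C_\alpha$.

Put $\Phi=\Phi_{i_1}\cup\Phi_{i_\mu}$. By the choice of $\mu$, there are $1<\alpha<\mu\le\beta<2\mu$ such that $C_\alpha$ and $C_\beta$ contain no vertex of $\Phi$ and no end of an edge of $\Phi$. Also $a_\alpha,b_{\beta+1}\notin\Phi$. So in $Q-\Phi$, the vertex $d_\alpha$ is connected to $a_\alpha$, and $d_\beta$ is connected to $b_{\beta+1}$. One of the $2p+1$ paths between $a_\alpha$ and $b_{\beta+1}$ survives as well. This connects an inner and an outer edge of the pair $(i_1,i_\mu)$, a contradiction. ∎

### 5.2 Counting exposed edges

A set $Q_0\subseteq Q$ *preserves* a vertex set $W$ if, for every fault set $\Phi$ of size at most $2p$, any two vertices of $W$ that are connected in $Q-\Phi$ are also connected in $Q_0-\Phi$.

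**Definition 5.3.** Let $J\subseteq Q_0$. An edge $uv\in J$ is *exposed in $J$* (relative to $Q_0$) if, for some admissible $\Phi$, the vertices $u$ and $v$ lie in distinct components of $J-\Phi$ that both meet $\partial_{Q_0}J$.

We record two observations.

**(E1)** *If $e\in J'\subseteq J$ and $e$ is exposed in $J$, then $e$ is exposed in $J'$.* Indeed, take a path in $J-\Phi$ from an end of $e$ to $\partial_{Q_0}J$. Its longest initial part within $J'$ ends in $\partial_{Q_0}J'$.

**(E2)** *A component of $J-\Phi$ that avoids $\partial_{Q_0}J$, and whose vertices are incident with $J$, is also a component of $Q_0-\Phi$.* Indeed, all edges of $Q_0$ touching it belong to $J$.

**Lemma 5.4.** *There is an integer $g\ge1$, depending only on $k$ and $\varepsilon$, with the following property. Let $Y\subseteq J\subseteq Q_0\subseteq Q$, where $Y$ is a transversal and $Q_0$ preserves the set of ends of its edges. If all edges of $Y$ are exposed in $J$, then $|Y|\le g\,|\partial_{Q_0}J|$.*

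*Proof.* We write $\partial$ for $\partial_{Q_0}$ and put $b=|\partial J|$. If $b=0$, then $Y=\emptyset$. So it suffices to prove $|Y|\le g\max(b-2p,1)$, which we do by induction on $|J|$. For $e\in Y$, fix a witnessing fault set $\Phi_e$, which necessarily contains $e$. Let $A_e$ and $B_e$ be the components of $J-\Phi_e$ containing the ends of $e$.

Suppose first that for some $e$, both $A_e$ and $B_e$ contain more than $3p$ vertices of $\partial J$. Let $J_1$ consist of the edges of $J$ touching $B_e$, and let $J_2=J\setminus J_1$. At most $p$ vertices outside $B_e$ are incident with $J_1$. Therefore
$$|\partial J_1|>2p,\qquad|\partial J_2|>2p,\qquad|\partial J_1|+|\partial J_2|\le b+2p.$$
By (E1) and induction, $|Y|\le g(|\partial J_1|-2p)+g(|\partial J_2|-2p)\le g(b-2p)$.

We may thus assume that for every $e\in Y$, the set $B_e\cap\partial J$ has at most $3p$ vertices. Call this nonempty set the *trace* of $e$. By Lemma 3.5, the traces containing a given vertex have a union of size at most $\rho(p,3p)$. Hence there are at most $2^{\rho(p,3p)}b$ distinct traces. Since $b\le(2p+1)\max(b-2p,1)$, the following claim completes the proof.

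**Claim 5.5.** *The number of edges of $Y$ with a given trace is bounded in terms of $k$ and $\varepsilon$.*

*Proof of the claim.* Let $e_1,\dots,e_m$ have the same trace, with $m$ large. Write $\Phi_i,A_i,B_i$ for the associated sets, and $e_i=u_iv_i$ with $u_i\in A_i$ and $v_i\in B_i$. We pass to long subsequences, keeping the name $m$ for the length.

By the sunflower lemma, we may assume that the sets $\Phi_i\cup\{u_i,v_i\}$ form a sunflower. We may further assume that its core contains no $e_i$ and meets every $\Phi_i$ in the same set $\Phi_0$. Then $\Phi_i\cap\Phi_j=\Phi_0$ for $i\ne j$. For $l\neq i$, we have $e_l\notin\Phi_i$. No end of $e_l$ lies in $\Phi_i$ either, since it would belong to $\Phi_0\subseteq\Phi_l$. Thus $e_l$ lies in one component of $J-\Phi_i$.

Color the pair $i<j$ according to whether $B_i$ contains $e_j$ and whether $B_j$ contains $e_i$. By Ramsey's theorem, we may assume that all pairs have the same color. There are three cases.

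*No $B_i$ contains any $e_l$ with $l\ne i$.* The sets $B_i$ share a vertex of the trace, and each contains $v_i$ but no other $v_l$. Lemma 3.5 gives $m\le\rho(p,1)$.

*Every $B_i$ contains every $e_l$ with $l\ne i$.* Then $A_i$ contains $u_i$ but no other $u_l$. For $i>1$, it contains both $u_i\in B_1$ and a vertex of $\partial J$ outside the trace, hence outside $B_1$. So $A_i$ contains a vertex of $\Phi_1$ or an end of an edge of $\Phi_1$. Lemma 3.5 gives $m-1\le2p\,\rho(p,1)$.

*After possibly reversing the order, $B_i$ contains $e_l$ exactly when $l<i$.* For $i<j$, the set $D=B_j\setminus(B_i\cup\Phi_i)$ is a union of components of $J-\Phi_i-\Phi_j$. It avoids $\partial J$, because the traces agree. By (E2), it is a union of components of $Q_0-\Phi_i-\Phi_j$. It contains the edges $e_l$ with $i<l<j$ and is disjoint from those with $l<i$ or $l>j$. Since $Q_0$ preserves the ends of these edges, we have found a ring, and Lemma 5.2 bounds $m$. ∎

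This concludes the proof of the lemma. ∎

## 6 Exchanging a piece

In this section and the next, let $O\ne H$ be feasible. Put $L=H\cup O$ and $\Delta=H\triangle O$, and fix a decomposition $\mathcal T$ of $L$.

**Definition 6.1.** A nonempty set $R\subseteq\Delta$ is a *piece* if there are sets $R\subseteq J\subseteq L_0\subseteq L$ such that $L_0$ preserves, in $L$, the ends of the edges of $R$, and
$$c(R^*)+c\big((J\cap\Delta)\setminus R\big)\le6\eta\,c(R).\tag{1}$$
Here $R^*$ is the set of edges of $R$ that are exposed in $J$ relative to $L_0$.

**Lemma 6.2.** *Let $R$ be a piece and let $Q\in\{H,O\}$. There is $Z\subseteq L$ with $c(Z)\le14k\eta\,c(R)$ such that $(Q\triangle R)\cup Z$ is feasible.*

*Proof.* Let $Q'$ be the other member of $\{H,O\}$. Define $\xi$ to be $1$ on $(Q\triangle R)\cup R^*\cup(J\setminus R)$, to be $\eta$ on the remaining edges of $R$, and to be $0$ elsewhere. Note that $\xi\ge\eta$ on $J$ and $\xi=1$ on $Q'\cap J$.

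We check that $\xi$ satisfies every cut $(A,S,B)$. Let $F=\delta_J(A,B)$.

- If $|F|>w$, then $\xi(F)\ge\eta w\ge k$.
- If $F\cap R\subseteq R^*$, then $\xi=1$ on $\delta_Q(A,B)$, and $Q$ is feasible.
- Otherwise $\Phi=S\cup F$ is admissible and some edge $uv\in F\cap R$ is not exposed. Its ends lie in distinct components of $J-\Phi$, so one of these avoids $\partial_{L_0}J$. By (E2), $u$ and $v$ are disconnected in $L_0-\Phi$, and hence in $L-\Phi$. As $Q'\subseteq L$ is feasible, $|Q'\cap F|+|S|\ge k$. Since $\xi=1$ on $Q'\cap F$, the cut is satisfied.

Let $c'$ be zero on $Q\triangle R$ and equal to $c$ elsewhere. We have $H\cap O\subseteq Q\triangle R$, so by (1) the $c'$-cost of $\xi$ is at most $7\eta\,c(R)$. Apply Lemma 3.3, and let $Z$ be the part of the resulting set outside $Q\triangle R$. ∎

The repair may consist of arbitrarily many edges. Nevertheless, a minimal repair stays within the reach of Lemma 4.3.

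**Lemma 6.3.** *Let $R\subseteq\Delta$ be $r$-narrow in $\mathcal T$, and let $Z\subseteq L$ be inclusion-minimal such that $H'=(H\triangle R)\cup Z$ is feasible. Then $H'$ is a $t$-neighbor of $H$ for $t=(r+1)(q+gK)$.*

*Proof.* Let $L'=H\cup H'\subseteq L$. Take any decomposition of $L'$ and a transversal $Y\subseteq H\triangle H'$ in it. We show that $|Y|\le t$.

For a node $x$ of $\mathcal T$, the pair $(\mathsf{cone}(x),V\setminus\mathsf{comp}(x))$ is a separation of $L'\cup P$ of order at most $K$. By Lemma 5.1, we have $|Y\cap L_x|\le q$ or $|Y\setminus L_x|\le q$. The root satisfies the second inequality. Let $x$ be a lowest node that satisfies it. Then every item of $\mathcal T$ at $x$ contains at most $q$ edges of $Y$.

Let $J$ consist of the edges of $L'$ in those items at $x$ that avoid $R$. At most $r$ items are left out, so
$$|Y\setminus J|\le(r+1)q\qquad\text{and}\qquad|\partial_{L'}J|\le(r+1)K.$$
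Since $J$ avoids $R$, we have $J\subseteq H'$ and $Y\cap J\subseteq Z\setminus H$.

Let $e\in Y\cap J$. By minimality of $Z$, there is a cut $(A,S,B)$ with $e\in\delta_{H'}(A,B)$ and $|\delta_{H'}(A,B)|+|S|=k$. The set $\Phi=S\cup\delta_J(A,B)$ is admissible, has size at most $k$, and separates the ends of $e$ in $J$. If one of the two components avoided $\partial_{L'}J$, then by (E2) the graph $L'-\Phi$ would be disconnected. As $e\notin H$, the fewer than $k$ faults in $\Phi\setminus\{e\}$ would disconnect $H$, contrary to feasibility.

So all edges of $Y\cap J$ are exposed in $J$ relative to $L'$. Lemma 5.4, with $Q_0=Q=L'$, gives $|Y\cap J|\le g(r+1)K$. ∎

## 7 Finding a piece in a minor-free graph

The goal of this section is the following statement.

**Lemma 7.1.** *There is a piece that is $r$-narrow in $\mathcal T$, where $r$ depends only on $h$, $k$, and $\varepsilon$.*

### 7.1 Divisions with respect to terminals

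We need a version of Frederickson's divisions [Fre87] in which the bounds depend only on the number of terminals. Put $p'=2p+1$. A graph $M$ with a vertex set $T$ is *taut* if for every edge $uv$ with $u,v\notin T$ there is a fault set $\Phi$ of size at most $p'$ such that $u$ and $v$ lie in distinct components of $M-\Phi$ that both meet $T$.

**Lemma 7.2.** *For every $0<\theta<1$ there is $r_1=r_1(h,p,\theta)$ such that the following holds. If $(M,T)$ is taut and $M$ is $K_h$-minor-free, then the edges of $M$ can be partitioned into parts, each incident with at most $r_1$ vertices of $T$, whose boundary sizes sum to at most $\theta|T|$.*

*Proof.* We may assume $T\ne\emptyset$, since otherwise $M$ has no edges. We first bound the treewidth of $M$.

Suppose $M$ has a model of the $\ell\times\ell$ grid with $\ell>p'$. Select $\ell\lfloor\ell/2\rfloor$ disjoint pairs of adjacent branch sets, and an edge joining each pair. At most $|T|$ of these edges touch $T$. For any other selected edge, take a fault set $\Phi$ given by tautness. It hits at most $p'$ rows and $p'$ columns of the model. The intact rows and columns lie in one component of $M-\Phi$, and every other component meets at most $p'^2$ branch sets. So one end of the edge lies in a component that contains a terminal and meets at most $p'^2$ branch sets.

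These ends belong to distinct branch sets. By Lemma 3.5, each terminal accounts for at most $\rho(p',p'^2)$ of them. Hence $\ell=O_p(\sqrt{|T|})$. By Theorem 3.6, the treewidth of $M$ is at most $D\sqrt{|T|}-1$ for a constant $D=D(h,p)\ge1$.

Let $r_1=\lceil3(40D/\theta)^2\rceil$ and $m=|T|$. If $m\le r_1$, we use a single part. Otherwise, the treewidth bound gives a separation $(V_1,V_2)$ of order at most $D\sqrt m$ such that each of $V_1\setminus V_2$ and $V_2\setminus V_1$ contains at most $2m/3$ terminals. Distribute the edges between graphs $M_1$ on $V_1$ and $M_2$ on $V_2$, and put $T_i=(T\cap V_i)\cup(V_1\cap V_2)$. Each $(M_i,T_i)$ is taut, because a path can leave $M_i$ only through $T_i$. Moreover,
$$m/3\le|T_i|<m\qquad\text{and}\qquad|T_1|+|T_2|\le m+2D\sqrt m.$$
We recurse on both sides.

We claim that for $m\ge r_1/3$, the separators used have total size at most $\theta m/2-20D\sqrt m$. For $m\le r_1$ this holds because the expression is nonnegative. For $m>r_1$, induction bounds the total by
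$$D\sqrt m+\tfrac\theta2\,(m+2D\sqrt m)-40D\sqrt{m/3}\ \le\ \tfrac\theta2\,m-20D\sqrt m.$$
Finally, a vertex incident with $j\ge2$ parts has appeared in at least $j-1\ge j/2$ separators. So the boundary sizes sum to at most $\theta m$. ∎

### 7.2 Proof of Lemma 7.1

Define the *weight* of an edge set $I$ as $\omega(I)=c(I\cap\Delta)$. Put
$$C=\lceil3gK/\eta\rceil\qquad\text{and}\qquad\Lambda=\lceil\eta^{-2C}\rceil.$$

**Flat indices.** At a node of $\mathcal T$, sort the items by weight, and let $\omega_1\ge\omega_2\ge\cdots$ be their weights, followed by zeros. Let $\sigma_i=\sum_{l>i}\omega_l$. An index $i\ge1$ is *flat* if $\sigma_i>C\,i\,\omega_{i+1}$. There are finitely many flat indices.

If $l$ is not flat, then $\sigma_{l+1}\le(1-\frac1{Cl})\sigma_l$. So if $i\ge1$ and no index greater than $i$ is flat, then
$$\sigma_{2\Lambda i}\ \le\ \sigma_i\exp\Big(-\frac1C\sum_{l=i+1}^{2\Lambda i-1}\frac1l\Big)\ \le\ \sigma_i\Big(\frac{i+1}{2\Lambda i}\Big)^{1/C}\ \le\ \eta^2\sigma_i.\tag{2}$$

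**Trimming.** A node is *tame* if no node of its subtree has a flat index. For tame $y$, we define a set $\mathsf{trim}(L_y)\subseteq L_y\cap\Delta$ from the bottom up. For a singleton item, put $\mathsf{trim}(\{e\})=\{e\}\cap\Delta$.

An item at $y$ is *near* if it contains an edge of $\Delta$ that is exposed in $L_y$ relative to $L$, and *far* otherwise. By Lemma 5.4, there are at most $gK$ near items. We *retain* the near items and the $2\Lambda gK$ heaviest items, and let $\mathsf{trim}(L_y)$ be the union of $\mathsf{trim}(I)$ over the retained items $I$. This set is $r_0$-narrow for $r_0=(2\Lambda+1)gK$.

The far items have total weight at least $\sigma_{gK}$. Hence (2) gives
$$\omega(\text{items not retained})\le\eta^2\,\omega(\text{far items}).\tag{3}$$

Let $\mathsf{loss}(I)=\omega(I)-c(\mathsf{trim}(I))$. A tame node $y$ is *lossy* if $\mathsf{loss}(L_y)>\eta\,\omega(L_y)$. We distinguish three cases.

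**Case 1: some node is lossy.** Let $y$ be a lowest such node. For $z$ in the subtree of $y$, let $\mathsf{ex}(L_z)$ be the weight of the edges exposed in $L_z$. For a singleton item $I$, put $\mathsf{ex}(I)=\omega(I)$. We show from the bottom up that
$$\mathsf{loss}(L_z)\le(\eta+\eta^2)\big(\omega(L_z)-\mathsf{ex}(L_z)\big).\tag{4}$$
Every near item at $z$ satisfies the analogous inequality, by induction or trivially. No child of $z$ is lossy, so by (3) the far items contribute at most an $\eta+\eta^2$ fraction of their weight to $\mathsf{loss}(L_z)$. By (E1), $\mathsf{ex}(L_z)$ is at most the sum of $\mathsf{ex}(I)$ over the near items. Summing these bounds proves (4).

Since $y$ is lossy, (4) implies $\mathsf{ex}(L_y)\le\eta\,\omega(L_y)$. It also gives $\mathsf{loss}(L_y)\le2\eta\,\omega(L_y)$. Take $R=\mathsf{trim}(L_y)$, $J=L_y$, and $L_0=L$. Then $c(R)\ge\omega(L_y)/2>0$, and the left side of (1) is at most $3\eta\,\omega(L_y)$. So $R$ is a piece.

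**Case 2: no node is lossy and the root is tame.** Take $R=\mathsf{trim}(L)$ and $J=L_0=L$. The boundary is empty, so no edge is exposed. Also $c(\Delta\setminus R)\le\eta\,c(\Delta)$. So $R$ is a piece.

**Case 3: no node is lossy and the root is not tame.** Let $x$ be a lowest node with a flat index, and let $i$ be its largest flat index. All children of $x$ are tame, so every item $I$ at $x$ satisfies $c(\mathsf{trim}(I))\ge(1-\eta)\omega(I)$.

Put $j=2\Lambda i$. Call the first $i$ items at $x$ *heavy*, those in positions $i+1,\dots,j$ *medium*, and the rest *light*. The *attachments* of an item $L_y$ are the vertices of $\mathsf{adh}(y)$, and those of an item $\{e\}$ are the ends of $e$. Let $T_0$ consist of $\mathsf{adh}(x)$ and the attachments of the heavy items. Then $|T_0|\le2Ki$.

*Removing unnecessary light edges.* Mark every edge of $L$ that is not in a light item, and let $W$ be the set of ends of marked edges. Let $L_0\subseteq L$ be inclusion-minimal among the sets that contain all marked edges and preserve $W$. Let $U$ be the set of its unmarked edges.

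*An auxiliary graph.* We split the medium items into *bundles*. A singleton item is one bundle, with the same attachments. For an item $L_y$, group the components of $L[\mathsf{comp}(y)]$ by their neighborhoods in $L$. The edges touching one group form a bundle, whose attachments are that neighborhood. The neighborhood is nonempty, since $L$ is connected and $x$ has at least two items. Each item yields at most $2^K$ bundles, each with at most $K$ attachments.

Let $M$ consist of $U$ and, for every bundle, a star joining a new *center* to the attachments of the bundle. Each star arises from $L$ by contracting one component of a group or by subdividing an edge. As $h\ge4$, the graph $M$ is $K_h$-minor-free. Let $T$ consist of $T_0$, the attachments of the medium items, and the centers. Then
$$|T|\le K(j+1)+2^Kj\le6\cdot2^K\Lambda i.$$

**Claim 7.3.** *The pair $(M,T)$ is taut.*

*Proof of the claim.* An edge $uv$ of $M$ with $u,v\notin T$ belongs to $U$. By minimality of $L_0$, there are at most $2p$ faults after which two vertices of $W$ are connected in $L_0$, but only through this edge. Add the edge to these faults to obtain $\Phi$. Then $u$ and $v$ lie in distinct components of $L_0-\Phi$, both meeting $W$.

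A shortest path in $L_0-\Phi$ from $u$ to $W$ uses only edges of $U$. Its last vertex is incident with both a marked and an unmarked edge, and hence lies in $T$. The same holds for $v$.

Replace every fault that is an edge of a bundle, or a vertex of a bundle other than its attachments, by the center of that bundle. Call the result $\Phi'$. The two paths survive in $M-\Phi'$. A path from $u$ to $v$ in $M-\Phi'$ could be expanded to a walk in $L_0-\Phi$, so no such path exists. ∎

*Dividing.* Apply Lemma 7.2 with $\theta=1/(18\cdot2^K\Lambda)$. The boundary sizes sum to at most $i/3$. For each center incident with several parts, move its whole star into one of them. Moving an edge increases the sum by at most two, so the sum is now at most $(1+2K)i/3\le Ki$.

Replace the stars by their bundles. We obtain a partition $J_1,J_2,\dots$ of the union of $U$ and the medium items, in which every $J_\alpha$ meets at most $r_1$ medium items. A vertex of $\partial_{L_0}J_\alpha$ that is incident with no other part belongs to $T_0$. Therefore
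$$\sum_\alpha|\partial_{L_0}J_\alpha|\le3Ki.\tag{5}$$

*Averaging.* Let $R_\alpha$ consist of the edges of $J_\alpha$ that belong to $\mathsf{trim}(I)$ for some medium item $I$. Each $R_\alpha$ is $\max(r_0,r_1)$-narrow, and $L_0$ preserves the ends of its edges. By (2),
$$\sum_\alpha c(R_\alpha)\ge(1-\eta)(\sigma_i-\sigma_j)\ge(1-2\eta)\sigma_i>0.$$
The sets $J_\alpha$ have total weight at most $\sigma_i$, so
$$\sum_\alpha c\big((J_\alpha\cap\Delta)\setminus R_\alpha\big)\le2\eta\,\sigma_i.$$

Let $R_\alpha^*$ be the set of edges of $R_\alpha$ exposed in $J_\alpha$ relative to $L_0$. By Lemma 5.4, it meets at most $g|\partial_{L_0}J_\alpha|$ items at $x$, each of weight at most $\omega_{i+1}$. By (5) and flatness of $i$,
$$\sum_\alpha c(R^*_\alpha)\le3gK\,i\,\omega_{i+1}\le\frac{3gK}{C}\,\sigma_i\le\eta\,\sigma_i.$$
Thus the left sides of (1) sum to at most $3\eta\,\sigma_i\le6\eta\sum_\alpha c(R_\alpha)$. Hence some nonempty $R_\alpha$ satisfies (1) and is a piece.

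This concludes the proof of Lemma 7.1, with $r=\max(r_0,r_1)$. ∎

## 8 The approximation scheme: proof of Theorem 1.1

Let $r$ be given by Lemma 7.1, and put $t=(r+1)(q+gK)$. Start with $H=E$. Compute the order of Lemma 4.1 for $H$ and apply Lemma 4.3. If the result is cheaper than $H$, replace $H$ by it and repeat. Otherwise output $H$. The costs are polynomially bounded integers, so the algorithm runs in polynomial time.

Let $H$ be the output, and let $O$ minimize
$$f(Q)=c(Q)+\gamma\,c(Q\triangle H)$$
over all feasible sets $Q$. We claim that $O=H$.

Suppose not. By Lemma 7.1, there is an $r$-narrow piece $R$. Put $\beta=14k\eta$, so that $3\beta<\gamma$, and let $d=c(H\cap R)-c(O\cap R)$.

Lemma 6.2, applied to $O$, gives a feasible set $O'=(O\triangle R)\cup Z'$ with $c(Z')\le\beta\,c(R)$. We have $O'\triangle H\subseteq((O\triangle H)\setminus R)\cup Z'$. By the choice of $O$,
$$0\le f(O')-f(O)\le d+(1+\gamma)\beta\,c(R)-\gamma\,c(R).$$
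Hence $d\ge(\gamma-2\beta)\,c(R)$.

Now apply Lemma 6.2 to $H$, and shrink the repair $Z$ to an inclusion-minimal one. By Lemma 6.3, the set $H'=(H\triangle R)\cup Z$ is a $t$-neighbor of $H$. Its cost is
$$c(H')\le c(H)-d+\beta\,c(R)\le c(H)-(\gamma-3\beta)\,c(R)<c(H).$$
So the algorithm would not have stopped, a contradiction.

Thus $H$ minimizes $f$. Comparing it with an optimal solution gives $c(H)\le\mathrm{OPT}+\gamma(\mathrm{OPT}+c(H))$, and therefore
$$c(H)\le\frac{1+\gamma}{1-\gamma}\,\mathrm{OPT}\le(1+\varepsilon)\,\mathrm{OPT}.$$
This proves Theorem 1.1. ∎

## 9 Discussion

Graphs of bounded degree exclude a topological minor. By the hardness results cited in Section 1, minors therefore cannot be replaced by topological minors in Theorem 1.1, unless $\mathsf P=\mathsf{NP}$. Two other extensions seem worth studying.

First, the exponent of our running time depends on $h$, $k$, and $\varepsilon$, and it is very large. For planar graphs with a bounded cost ratio, the schemes of [NTZ25] for $k$-ECSS and $k$-VCSS run in linear time. Is there a scheme for arbitrary costs in minor-free graphs whose exponent is independent of $\varepsilon$?

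Second, our proof uses that the requirement is uniform and that solutions span all vertices. It would be interesting to handle pairwise requirements in $\{0,\dots,k\}$ in minor-free graphs, still without buying an edge twice.
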